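\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=2.7cm]{geometry}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\diff{{{\rm Diff}^+(S^1)}}
\def\mob{\text{\rm M\"ob}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\m{{\mathfrak m}}
\def\MI{{\rm MI}}
\def\Ad{{\rm Ad}\,}
\def\Exp{{\rm Exp}}
\def\Tr{{\rm Tr}\,}
\def\id{{\rm id}}
\def\re{{\rm Re}\,}
\def\la{\langle}
\def\ra{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf On the Existence of Diffeomorphism Symmetry and the Logarithmic
Law for Entanglement in Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
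\maketitle

\begin{abstract}
In any M\"obius covariant net on $S^1$ one can form the vacuum mutual
information of two intervals at distance $\epsilon$. We prove that its ratio
to $\log(1/\epsilon)$ always has a limit, that the limit is finite if and
only if the dual net is diffeomorphism covariant, and that it then equals
one sixth of the central charge of the dual net. No rationality or phase
space condition is assumed. There are two main consequences.
(1) A strongly additive net admits a $\diff$ symmetry if and only if its
mutual information diverges at most logarithmically.
(2) The dual of a diffeomorphism covariant net is always diffeomorphism
covariant, and a net with central charge $c$ obeys the law
$\frac c6\log(1/\epsilon)$ if and only if it is strongly additive.
In particular this law fails for the Virasoro nets with $c>1$.
\end{abstract}

\section{Introduction}

Which chiral conformal field theories have a stress-energy tensor, and can
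this be read off from the local algebras and the vacuum?

We describe a chiral theory by a M\"obius covariant net $\A$ of von Neumann
algebras on $S^1$. Carpi and Weiner \cite{CW} proved that the M\"obius
symmetry of a $4$-regular net has at most one extension to $\diff$, and
Weiner \cite{We} removed the regularity assumption. Existence is a different
matter. It was suggested in \cite{CW} that some regularity condition should
imply it, but infinite tensor products were used there to show that strong
additivity is not enough. The split property is necessary \cite{MTW}, and so
is the trace class condition \cite{HT}; these are not enough either
\cite{GLW,Ko}. Weiner \cite{We} extended the M\"obius symmetry of a large
class of nets, including the completely rational ones, to the group of $C^1$
piecewise M\"obius transformations. The passage to $\diff$ was left there as
a conjecture.

A second problem concerns entanglement. Write $S^1=\RR\cup\{\infty\}$ and let
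$\MI_\A(R)$ be the vacuum mutual information of the intervals $(-R,0)$ and
$(1,\infty)$. By M\"obius covariance, two intervals separated by a small gap
$\epsilon$ correspond to $R\sim{\rm const}/\epsilon$. The replica
calculations of \cite{HLW,CC} predict that $\MI_\A(R)\sim\frac c6\log R$ in a
theory with central charge $c$. Following work on free fermions and related
models \cite{LX}, Xu \cite{Xu} has recently proved this for all completely
rational diffeomorphism covariant nets. For a general diffeomorphism
covariant net he proves that $\MI_\A(R)$ is finite. The value of the
coefficient in general, irrational theories included, is raised as an open
problem by Kudler-Flam \cite[Sect.~4]{KF}, who needs it to identify the fixed
point values in the entropic $c$-theorem; see also \cite[Sect.~8.1]{Ra}.

Our main result (Theorem \ref{main}) treats the two problems together. Let
$\A^d$ be the dual net of $\A$. It is strongly additive, and it equals $\A$
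when $\A$ is strongly additive. We prove that, for \emph{every} M\"obius
covariant net,
\begin{equation}\label{law}
\lim_{R\to\infty}\frac{\MI_\A(R)}{\log R}=
\begin{cases}
c(\A^d)/6&\text{if $\A^d$ is diffeomorphism covariant,}\\
+\infty&\text{otherwise.}
\end{cases}
\end{equation}

Thus a strongly additive net has a stress-energy tensor exactly when it
satisfies the one-dimensional form of the area law (Corollary \ref{cor:sa}).
Next, the dual of a diffeomorphism covariant net is diffeomorphism covariant,
and $c(\A^d)\le c(\A)$, with equality only if $\A$ is strongly additive
(Theorem \ref{dual}). So the predicted coefficient is correct for all
strongly additive theories, rational or not, and for no others. Finally, the
coefficient is subject to the restrictions on unitary central charges even
for nets with no diffeomorphism symmetry (Corollary \ref{cor:quant}). We do
not decide whether strong additivity and the split property alone imply the
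logarithmic bound.

Several earlier ideas enter the proof. Fawzi and Renner \cite{FR} showed that
a bound on conditional mutual information gives approximate recovery of a
state; see \cite{FHSW} for von Neumann algebras. Vardhan, Wei and Zou
\cite{VWZ} studied this recovery in conformal field theory, and noted that
the bound keeps its fidelity from vanishing in the continuum limit. We use
this mechanism to produce symmetries: for half-lines the recovery maps are
piecewise M\"obius transformations. These transformations, and the flows with
four fixed points that we rely on, come from \cite{CW,We}. The idea of
obtaining Virasoro generators as Fourier sums of modular Hamiltonians is
developed, for chiral edge states, in \cite{KLLMS}. That fields without a
stress-energy tensor may violate the area law was found in \cite{BCM}.

Sect.~\ref{sec:prel} collects the tools. In Sect.~\ref{sec:pcw} a logarithmic
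bound is shown to yield unitaries implementing certain piecewise M\"obius
transformations, as boundary values of an analytic family of contractions. In
Sect.~\ref{sec:est} we estimate and differentiate these unitaries, and in
Sect.~\ref{sec:T} we construct the stress-energy tensor. The coefficient and
the converse implication are obtained in Sect.~\ref{sec:coef}, and
Sect.~\ref{sec:appl} contains the applications.

\section{Preliminaries}\label{sec:prel}

\subsection{M\"obius covariant nets and their duals}

We use the definitions of M\"obius covariant net, strong additivity and
diffeomorphism covariance given in \cite[Sect.~2]{CW}. In particular the
Hilbert space $\H$ is separable and infinite dimensional, and the
Reeh--Schlieder property, Haag duality on $S^1$, additivity and
irreducibility hold. The vacuum vector is $\Omega$ and its state is $\omega$.
Scalar products are linear in the second variable, and $C$ denotes a constant
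which may change from line to line.

Vector fields are written as functions, either of $x\in\RR$ or of the angle
$\theta$; Fourier coefficients $\hat f_m$ refer to $\theta$. Let $\m$ be the
space of real M\"obius vector fields. For $X\in\m$ we write
$U(\Exp(tX))=e^{itT(X)}$. For an interval $I$ let $\beta_I\in\m$ be the field
that is positive on $I$ and vanishes at its endpoints with derivatives
$\pm1$. Thus $\beta_{(a,b)}=(x-a)(b-x)/(b-a)$ and $\beta_{(a,\infty)}=x-a$.
The Bisognano--Wichmann property says that the vacuum modular group of the
algebra of $I$ is $\Delta_I^{it}=U(\Exp(-2\pi t\beta_I))$.

By \cite[Sect.~1]{GLW} there is a strongly additive M\"obius covariant net
$\A^d$ on $\H$, with the same vacuum, such that
\[
\A^d(a,b)=\A(-\infty,b)\cap\A(a,\infty)\supset\A(a,b).
\]
This is the {\bf dual net}. The two nets agree on half-lines, and their
M\"obius representations agree on translations and dilations. One has
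$\A=\A^d$ if and only if $\A$ is strongly additive.

Given a net $(\B,U)$, call an operator $x$ smooth if
$g\mapsto\Ad U(g)(x)$ is smooth in norm. Smooth operators and the $U(g)$ act
continuously on the domains $\D(L_0^k)$, $k=\frac12,1,2,\dots$ Let $\B_0(J)$
be the $*$-algebra of smooth operators lying in $\B(J_0)$ for some
$J_0\Subset J$. By smearing, it is weakly dense in $\B(J)$.

We recall that \emph{$\B_0(J)\Omega$ is a core for $L_0$}, and hence for
$L_0^{1/2}$ (cf.\ \cite{We}). Indeed, suppose that
$\xi\perp(1+L_0)\B_0(J)\Omega$ and let $x\in\B_0(J)$. The function
$\la\xi,e^{i\theta L_0}(1+L_0)x\Omega\ra$ vanishes for small $\theta$, hence
identically because $L_0\ge0$. So each spectral component of $\xi$ is
orthogonal to $\B_0(J)\Omega$, and $\xi=0$.

\subsection{Diffeomorphism covariance}\label{sub:diff}

Let $\B$ be diffeomorphism covariant, with representation $V$, central charge
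$c$ and stress-energy tensor $\Theta(f)=\sum\hat f_mL_m$. The facts in this
subsection are used only in Sects.~\ref{sec:coef} and \ref{sec:appl}.

Let $f$ be real with $\|f\|_{3/2}=\sum|\hat f_m|(1+|m|^{3/2})<\infty$. This
holds if $f$ is $C^1$ and piecewise smooth. By \cite[Sect.~4]{CW},
$\Theta(f)$ is essentially self-adjoint on every core of $L_0$, it is
affiliated with $\B(I)$ if $f$ vanishes on $I'$, and
\begin{equation}\label{eb}
\|\Theta(f)\xi\|\le C\|f\|_{3/2}\|(1+L_0)\xi\|.
\end{equation}
The Trotter formula, used as in \cite[Prop.~5.4]{CW}, then gives:
\begin{itemize}
\item[(T)] If $f=X\in\m$ on $I$, and $\Exp(sX)J\subset I$ for all $s$ between
$0$ and $t$, then $\Ad e^{it\Theta(f)}=\Ad U(\Exp(tX))$ on $\B(J)$.
\end{itemize}

Let $\varrho$ be a compactly supported diffeomorphism of $\RR$, with
Schwarzian derivative $\{\varrho,x\}$, and put $\Psi=V(\varrho)^*\Omega$.
Then $\Psi\in\D(L_0)$ and
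\begin{equation}\label{schw}
\la\Psi,\Theta(f)\Psi\ra=-\frac c{24\pi}\int f(x)\{\varrho,x\}\,dx .
\end{equation}
Let $S_I$ be the relative entropy $S(\omega_\Psi\|\omega)$ on $\B(I)$ and set
$E_I=-\frac c{12}\int_I\beta_I(x)\{\varrho,x\}dx$. Hollands and Panebianco
\cite{Ho,Pa} proved that
\begin{align}
S_{(b,\infty)}&=\frac c{24}\int_b^\infty(x-b)
\Big(\frac{\varrho''}{\varrho'}\Big)^2dx
=E_{(b,\infty)}+\frac c{12}\log\varrho'(b),\label{HP1}\\
S_{(a,b)}&=E_{(a,b)}+\frac c{12}\log\big(\varrho'(a)\varrho'(b)\big)
-\frac c6\log\frac{\varrho(b)-\varrho(a)}{b-a}.\label{HP2}
\end{align}
The formulas are stated there for Virasoro nets. They hold for $\B$ because
both states are invariant under the conditional expectation onto the Virasoro
subnet, cf.\ \cite[Lemma~3.2]{Xu}.

\subsection{Relative entropy and mutual information}\label{sub:ent}

Let $\Psi$ be a cyclic and separating unit vector for a von Neumann algebra
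$\M$, with states $\omega_\Psi$ on $\M$ and $\omega'_\Psi$ on $\M'$. For a
normal semifinite faithful (n.s.f.) weight $\psi$ on $\M$, the spatial
derivative $d\psi/d\omega'_\Psi$ is the injective positive operator whose
quadratic form is the closure of
\begin{equation}\label{form}
x\Psi\mapsto\psi(xx^*)\qquad(x\in\M,\ \psi(xx^*)<\infty).
\end{equation}
Its imaginary powers implement the modular group of $\psi$ on $\M$, and their
action on $\M'$ does not depend on $\psi$. Moreover \cite{Co}
\begin{equation}\label{chain}
(d\psi_1/d\psi')^{it}=(D\psi_1:D\psi_2)_t\,(d\psi_2/d\psi')^{it},\qquad
(d\psi/d\psi')^{-1}=d\psi'/d\psi .
\end{equation}
Suppose that $\psi$ is a state and that $\M_R$ are subalgebras increasing to
$\M$ for which $\Psi$ is cyclic. Then the spatial derivatives of the $\M_R$
converge to that of $\M$ in the strong resolvent sense, by Kaplansky's
theorem and monotone convergence of forms. So their imaginary powers converge
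strongly. We refer to this as \emph{martingale convergence}, cf.\ \cite{Ar}.

Araki's relative entropy is
$S(\omega_\Psi\|\psi)=-\la\Psi,\log(d\psi/d\omega'_\Psi)\Psi\ra$. If
$xy\mapsto x\otimes y$ extends to an isomorphism of
$\A(-R,0)\vee\A(1,\infty)$ onto the von Neumann tensor product, we put
$\MI_\A(R)=S(\omega\|\omega\otimes\omega)$ on this algebra. Otherwise we put
$\MI_\A(R)=\infty$. By monotonicity of relative entropy, $\MI_\A$ is
nondecreasing and $\MI_\A\le\MI_{\A^d}$.

We say that a family of unitaries $Z_t$ has {\bf rate} $\alpha\in\RR$ at a
unit vector $\Psi$ if
\[
\la\Psi,Z_t\Psi\ra=1+i\alpha t+o(t)\qquad(t\to0).
\]
In that case $\|(Z_t-1)\Psi\|^2=\|(Z_t^*-1)\Psi\|^2=o(t)$. Hence
\emph{rates add under products} and change sign under adjoints, as in
\cite[Lemma~3.1]{Xu}. Suppose that $S=S(\omega_\Psi\|\psi)$ is finite. Then
$\log(d\psi/d\omega'_\Psi)$ has a finite first absolute moment in $\Psi$. So
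$(d\psi/d\omega'_\Psi)^{it}$ has rate $-S$ at $\Psi$, and
$(D\omega_\Psi:D\psi)_t$ has rate $S$.

We shall also use the Bures metric on normal states of $\M$. For vector
states it is given by \cite{Bu,Al}
\begin{equation}\label{bures}
{\rm dist}(\omega_\xi,\omega_\eta)^2
=2-2\sup\{|\la\xi,y\eta\ra|:\ y\in\M',\ \|y\|\le1\}.
\end{equation}

\subsection{Bounded functions on a strip}

Let $\mathbb S=\{0<\re z<\frac12\}$. Boundary values are understood almost
everywhere. The next two lemmas are forms of the L\"owner--Heinz inequality
and of the Julia--Carath\'eodory theorem.

\begin{lemma}\label{loewner}
Let $\Delta_1\le\Delta_2$ be injective positive self-adjoint operators,
compared as forms. Then $\Delta_2^{-it}\Delta_1^{it}$ is the boundary value
at $z=it$ of a holomorphic function on $\mathbb S$ whose values are
contractions.
\end{lemma}
\begin{proof}
Let $\xi,\eta$ have compact spectral support for $\log\Delta_2$ and
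$\log\Delta_1$ respectively. The entire function
$\la\Delta_2^{-\bar z}\xi,\Delta_1^z\eta\ra$ is bounded on $\mathbb S$. On
both boundary lines it is bounded by $\|\xi\|\|\eta\|$, since
$\|\Delta_1^{1/2}\Delta_2^{-1/2}\|\le1$. Apply the three lines theorem.
\end{proof}

For a holomorphic function $G$ on $\mathbb S$ with $|G|\le1$ set
\[
\delta[G]=\sup_{0<x<1/2}\pi\cot(\pi x)\,\re(1-G(x))\in[0,\infty].
\]
This quantity is lower semicontinuous under pointwise convergence.

\begin{lemma}\label{julia}
The supremum is an increasing limit as $x\downarrow0$. If
$\delta[G]<\infty$, then:
\begin{itemize}
\item[(i)] $\int_{-1}^1(1-|G(it)|)\,t^{-2}dt<\infty$, and $G(it)\ne0$ a.e.;
\item[(ii)] if $H$ is holomorphic on $\mathbb S$, $|H|\le1$ and
$H(it)=G(it)(1-i\alpha t+o(t))$ with $\alpha\in\RR$, then
$\delta[H]=\delta[G]+\alpha$.
\end{itemize}
\end{lemma}
\begin{proof}
The map $w=\tan\pi z$ takes $\mathbb S$ onto the right half-plane and $it$ to
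$i\tanh\pi t$. Regard $u=\re(1-G)\ge0$ as a function of $w$. For $w>0$
Poisson's formula reads $\pi u(w)/w=\int u(iv)(w^2+v^2)^{-1}dv$. This gives
the monotonicity and $\delta[G]=\int u(iv)v^{-2}dv$. Claim (i) follows, since
$G$ is bounded and not identically zero.

For (ii) put $K=(G-H)/z$. The bounded functions $(G-H)/(z+\epsilon)$ have
boundary values bounded independently of $\epsilon>0$, so $K$ is bounded. The
boundary values of $K-\alpha G$ tend to zero at the origin, and hence
$K(x)-\alpha G(x)\to0$ as $x\downarrow0$. Also $G(x)\to1$, because
$|1-G|^2\le2u$. Now use $(1-H)/x=(1-G)/x+K$.
\end{proof}

\section{Piecewise M\"obius symmetries from the entropy bound}\label{sec:pcw}

From here up to Proposition \ref{value} we fix a M\"obius covariant net $\A$
such that
\begin{equation}\label{hyp}
\kappa:=\liminf_{R\to\infty}\frac{\MI_\A(R)}{\log R}<\infty .
\end{equation}
In particular $\MI_\A$ is finite everywhere. We write $\B=\A^d$, and
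\emph{$U$, $T$ and $L_0$ refer to $\B$}.

Let $\Gamma$ be the group of orientation preserving $C^1$ diffeomorphisms of
$S^1$ which are M\"obius on each component of the complement of a finite set.
The points of the smallest such set are the \emph{break points}. A bounded
operator $W$ \emph{intertwines} $\gamma\in\Gamma$ if
\begin{equation}\label{int}
Wx=\Ad U(g)(x)\,W\qquad(x\in\B(J))
\end{equation}
whenever $\gamma=g\in\mob$ on the interval $J$. By additivity and strong
additivity it is enough to check this for those $J$ whose closure avoids some
finite set. If a unitary intertwines $\gamma$, we say that it
\emph{implements} $\gamma$.

The algebras of the pieces of $\gamma$ generate ${\rm B}(\H)$, and so do
those of their images. Hence $W_1^*W_2$ and $W_1W_2^*$ are scalars for any
two intertwiners. So a nonzero intertwiner is a multiple of an implementing
unitary, and the latter is unique up to a phase. The implementable elements
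form a subgroup of $\Gamma$ containing $\mob$.

For $a>0$ and $0<R\le\infty$ put $\M_{R,a}=\A(-R,0)\vee\A(a,\infty)$, and let
$D_{R,a}$ be its vacuum modular operator. Since
$\M_{\infty,a}'=\B(0,a)$, martingale convergence gives
\begin{equation}\label{mart}
D_{R,a}^{it}\longrightarrow D_{\infty,a}^{it}=U(\Exp(2\pi t\beta_{(0,a)}))
\qquad(R\to\infty).
\end{equation}
For finite $R$ let $\sigma=\omega\otimes\omega$ be the product state on
$\M_{R,a}$, and set $\Delta_{R,a}=d\sigma/d\omega'$. Then
$\Ad\Delta_{R,a}^{it}$ acts on each of $\A(-R,0)$ and $\A(a,\infty)$ as the
vacuum modular group of that algebra. On $\M_{R,a}'$ it acts as
$\Ad D_{R,a}^{it}$.

Let $0<a<b$. By (\ref{form}) we have $\Delta_{R,a}\le\Delta_{R,b}$. Lemma
\ref{loewner} gives a contraction valued holomorphic function $F_R$ with
\[
F_R(it)=\Delta_{R,b}^{-it}\Delta_{R,a}^{it}.
\]
Its values commute with $\A(-R,0)$. At $\Omega$ the family $F_R(it)$ has rate
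$-\delta_R(a,b)$, where
\[
\delta_R(a,b)=\MI_\A(R/a)-\MI_\A(R/b).
\]
Lemma \ref{julia}(ii), with $G=1$, shows that
$\delta[\la\Omega,F_R\Omega\ra]=\delta_R(a,b)$. Summing these increments
along a geometric progression, and using the monotonicity of $\MI_\A$, we get
\begin{equation}\label{incr}
\liminf_{R\to\infty}\delta_R(a,b)\le\kappa\log(b/a).
\end{equation}

Take $R_n\to\infty$ such that $\delta_{R_n}(a,b)$ has a finite limit. After
passing to a subsequence, $F_{R_n}(z)$ converges weakly for all
$z\in\mathbb S$. We call the limit $F$ a \emph{limit function} for $(a,b)$.
Its values are contractions commuting with $\B(-\infty,0)$. We write $W(t)$
for its weak boundary value at $it$, and $G=\la\Omega,F\Omega\ra$. By
semicontinuity
\begin{equation}\label{lsc}
\delta[G]\le\lim_n\delta_{R_n}(a,b)<\infty .
\end{equation}
Bounded pointwise convergence on $\mathbb S$ implies weak* convergence of the
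boundary functions. So if $\xi_{n,t}$ and $\eta_t$ are unit vectors,
continuous in $t$, and $\xi_{n,t}\to\xi_t$ in norm for each $t$, then
\begin{equation}\label{weak}
\la\xi_{n,t},F_{R_n}(it)\eta_t\ra\longrightarrow\la\xi_t,W(t)\eta_t\ra
\quad\text{weak* in }L^\infty(\RR).
\end{equation}

Set $b_t=a+e^{2\pi t}(b-a)$ and define
\[
\gamma_t=\gamma_t^{a,b}=
\begin{cases}
\id&\text{on }(-\infty,0),\\
\Exp(-2\pi t\beta_{(0,b)})\,\Exp(2\pi t\beta_{(0,a)})&\text{on }(0,a),\\
\Exp(-2\pi t\beta_{(0,b)})\,\Exp(-2\pi t\beta_{(a,\infty)})&\text{on }(a,b_t),\\
\Exp(2\pi t\beta_{(b,\infty)})\,\Exp(-2\pi t\beta_{(a,\infty)})&\text{on }(b_t,\infty).
\end{cases}
\]
The last piece is the translation by $b-b_t$. Values and first derivatives
match at $0,a,b_t,\infty$, so $\gamma_t\in\Gamma$. Let $\bar\beta_I$ be equal
to $\beta_I$ on $I$ and to zero elsewhere. The velocity of $\gamma_t$ at
$t=0$ is $-k_{a,b}$, where
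\begin{equation}\label{kab}
k_{a,b}=2\pi\big(\bar\beta_{(0,b)}+\bar\beta_{(a,\infty)}
-\bar\beta_{(0,a)}-\bar\beta_{(b,\infty)}\big)\ge0 .
\end{equation}

\begin{proposition}\label{geom}
For almost every $t$, $W(t)$ is a nonzero multiple of a unitary implementing
$\gamma_t$.
\end{proposition}
\begin{proof}
Suppose that $\bar J$ lies in one of the four open pieces for all $t$ in an
open set $O$, and that $\gamma_t=g_t\in\mob$ there. Let $x\in\B(J)$. In the
first piece, $x$ commutes with $F$ and hence with $W(t)$. In the other three
pieces $\Ad F_R(it)(x)$ equals, respectively,
\[
\Ad(D_{R,b}^{-it}D_{R,a}^{it})(x),\qquad
\Ad(D_{R,b}^{-it}\Delta_{(a,\infty)}^{it})(x),\qquad
\Ad(\Delta_{(b,\infty)}^{-it}\Delta_{(a,\infty)}^{it})(x).
\]
The first formula holds because $\B(0,a)\subset\M_{R,a}'\subset\M_{R,b}'$.
For the second, note that $x\in\A(a,\infty)$ and that
$\Ad\Delta_{(a,\infty)}^{it}(x)\in\B(a,b)\subset\M_{R,b}'$. The third is
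clear.

By (\ref{mart}), in each case $\Ad F_R(it)(x)\to\Ad U(g_t)(x)$
$*$-strongly. Now (\ref{weak}) gives (\ref{int}) for $W(t)$ and almost every
$t\in O$. Countably many $J$, $O$ and $x$ suffice, so $W(t)$ intertwines
$\gamma_t$ a.e. It is nonzero a.e.\ by (\ref{lsc}) and Lemma \ref{julia}(i).
\end{proof}

\section{Estimates for the implementing unitaries}\label{sec:est}

If $V$ implements $\gamma$, put
$d(\gamma)=(2-2|\la\Omega,V\Omega\ra|)^{1/2}$. When $d(\gamma)<\sqrt2$ we
denote by $V(\gamma)$ the implementing unitary with
$\la\Omega,V(\gamma)\Omega\ra>0$, so that
$\|V(\gamma)\Omega-\Omega\|=d(\gamma)$.

We first look at a single break point. Let
$\N_s=\B(-\infty,0)\vee\B(e^s,\infty)$. Call $s\in\RR$ \emph{admissible} if
there is an isomorphism $\vartheta_s:\N_0\to\N_s$ which is the identity on
$\B(-\infty,0)$ and the translation by $e^s-1$ on $\B(1,\infty)$. In that
case let $m(s)={\rm dist}(\omega,\omega\circ\vartheta_s)$ on $\N_0$.

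\begin{lemma}\label{mu}
Every $s$ is admissible. The function $\mu(s)=s+\sup_{|u|\le s}m(u)$, $s\ge0$,
satisfies $\mu(ks)\le k\mu(s)$ for $k\in\NN$, and
\begin{equation}\label{dini}
\int_0^1\frac{\mu(s)^2}{s^2}\,ds<\infty .
\end{equation}
In particular $\mu(s)^2=o(s)$ as $s\to0$.
\end{lemma}
\begin{proof}
Conjugation by a dilation turns $\vartheta_s$ into an isomorphism
$\N_u\to\N_{u+s}$ and preserves $\omega$. So the admissible numbers form a
group, on which $m$ is even and subadditive.

Fix $a<b$ and a limit function. A unitary implementing $\gamma_t$ shows that
$s(t)=\log(b/b_t)$ is admissible and that $m(s(t))\le d(\gamma_t)$. By
Proposition \ref{geom}, for almost every $t$ there is such a unitary, and
$d(\gamma_t)^2\le2-2|G(it)|$. Since $s'(0)\ne0$, almost every small $s$ is
admissible, and therefore all $s$ are. By Lemma \ref{julia}(i), near zero we
have $m\le m_0$ a.e., with $m_0$ measurable and $m_0(v)^2/v^2$ integrable.

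For $0\le u\le s$ average the inequality $m(u)\le m(v)+m(u-v)$ over
$v\in(0,s)$. With the Schwarz inequality this gives
$m(u)^2\le\frac8s\int_{-s}^sm_0^2$ for small $s$. Now (\ref{dini}) follows
from Fubini's theorem. Finally
$\mu(s)^2\le2s\int_s^{2s}\mu(u)^2u^{-2}du=o(s)$.
\end{proof}

For $\gamma\in\Gamma$ let $j(\gamma)$ be the largest modulus of a jump of
$\gamma''/\gamma'$, computed in the angle. Both $j$ and $d$ are unchanged
when $\gamma$ is multiplied on the left by an element of $\mob$.

\begin{lemma}\label{vac}
Given an interval $I$ and $n\in\NN$, there are $C,\epsilon_0>0$ such that
$d(\gamma)\le C\mu(j(\gamma))$ for every implementable $\gamma$ which has at
most $n$ break points, all in $I$, and $j(\gamma)\le\epsilon_0$.
\end{lemma}
\begin{proof}
We may assume that $\gamma=\id$ on $I'$. An implementing unitary $V$ then
lies in $\B(I)$. Fix $\tilde I\Supset I$, and let $p_1<\dots<p_n$ be points
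of $I$ which include the break points. Let $g_k$ be the M\"obius piece of
$\gamma$ following $p_k$, and $g_0=\id$. The map $g_{k-1}^{-1}g_k$ fixes
$p_k$ with derivative one, and its second derivative there is the jump of
$\gamma''/\gamma'$.

Let $\zeta_k$ be the identity before $p_k$ and $g_{k-1}^{-1}g_k$ after $p_k$,
defined on $J_k=\zeta_{k+1}\cdots\zeta_n(\tilde I)$. For small $j(\gamma)$
the $J_k$ are intervals close to $\tilde I$, and
$\gamma=\zeta_1\cdots\zeta_n$ on $\tilde I$. Send $p_k$ to $\infty$. Up to
M\"obius maps on both sides, $\zeta_k$ becomes the map underlying
$\vartheta_s$, for some $|s|\le Cj(\gamma)$. So it induces an isomorphism
$\B(J_k)\to\B(J_{k-1})$ which moves the vacuum state by at most
$C\mu(j(\gamma))$. By strong additivity the product of these isomorphisms is
$\Ad V$. Hence
\begin{equation}\label{loc}
{\rm dist}(\omega,\omega\circ\Ad V)\le C\mu(j(\gamma))
\quad\text{on }\B(\tilde I).
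\end{equation}

To pass from states to vectors we use the cluster argument of \cite{FJ}. Let
$x\in\B(I)$ and $y\in\B(\tilde I')$ have zero vacuum expectation. By locality
the functions $\la y^*\Omega,z^{L_0}x\Omega\ra$, $|z|\le1$, and
$\la x^*\Omega,z^{-L_0}y\Omega\ra$, $|z|\ge1$, agree on an arc around $1$
which depends only on $I$ and $\tilde I$. Together they form a bounded
holomorphic function on the sphere minus the complementary arc, vanishing at
$0$. By the Schwarz lemma there is $q<1$, depending only on $I$ and
$\tilde I$, such that
\[
|\omega(yx)|\le q\max\{\|y^*\Omega\|\|x\Omega\|,\ \|x^*\Omega\|\|y\Omega\|\}.
\]
Now let $y\in\B(\tilde I')$ be any contraction, and put $v=|\omega(V)|$,
$w=|\omega(y)|$. Subtracting the vacuum expectations from $y$ and $V^*$ we get
\[
|\omega(yV^*)|^2\le\Big(wv+q\sqrt{1-w^2}\sqrt{1-v^2}\Big)^2
\le1-(1-q^2)(1-v^2).
\]
By (\ref{bures}) the square of the left side of (\ref{loc}) is at least
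$(1-q^2)(1-v^2)\ge(1-q^2)d(\gamma)^2/2$.
\end{proof}

For a cyclically ordered quadruple $Q=(q_1,\dots,q_4)$ let $f_Q$ be the $C^1$
vector field equal to $(-1)^{k-1}\beta_{(q_k,q_{k+1})}$ on $(q_k,q_{k+1})$.
Let $\varphi^Q_\tau\in\Gamma$ be its flow.

\emph{Every $\gamma\in\Gamma$ with break points in $Q$ has the form
$g\varphi^Q_\tau$ with $g\in\mob$.} Indeed, in terms of chordal distance,
$|\gamma(q_k)-\gamma(q_{k+1})|^2=\gamma'(q_k)\gamma'(q_{k+1})|q_k-q_{k+1}|^2$.
The alternating product of these four identities shows that $\gamma$
preserves the cross ratio of $Q$. So some $g^{-1}\gamma$ fixes $Q$ pointwise.
It is a dilation on each piece, and the $C^1$ condition ties the four
parameters together. In particular
\begin{equation}\label{decomp}
\gamma_t^{a,b}=g_t\,\varphi^{Q_t}_{\tau(t)},\qquad Q_t=(0,a,b_t,\infty).
\end{equation}
Here $g_t$ and $\tau(t)$ are smooth in $t$, since they are determined by the
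values and derivatives of $\gamma_t$ on $Q_t$.

\begin{lemma}\label{flows}
All the maps $\varphi^Q_\tau$ are implementable.
\end{lemma}
\begin{proof}
We have $j(\gamma_t^{a,b})=O(t)$, locally uniformly in $b$. By Lemma
\ref{vac} there is $t_0>0$, locally uniform in $b$, such that
$d(\gamma_t)\le1$ whenever $|t|<t_0$ and $\gamma_t$ is implementable. By
Proposition \ref{geom} any $t\in(-t_0,t_0)$ is a limit of such parameters
$t_k$. A weak limit point of the $V(\gamma_{t_k})$ intertwines $\gamma_t$ and
has vacuum expectation at least $1/2$. So $\gamma_t$ is implementable.

By covariance we may take $Q=(0,a,b_*,\infty)$. For small $t$ choose
$b=a+e^{-2\pi t}(b_*-a)$, so that $Q_t=Q$ in (\ref{decomp}). The resulting
$\tau$ is continuous in $t$ and vanishes only at $t=0$. Thus the group of all
$\tau$ for which $\varphi^Q_\tau$ is implementable contains a nondegenerate
interval.
\end{proof}

In what follows $P=\{p_1,\dots,p_n\}$ denotes a cyclically ordered set with
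$n\ge5$ \emph{odd}; any finite set is contained in one of these. Let $\m_P$
be the space of real $C^1$ vector fields which are M\"obius between
consecutive points of $P$. Let $\D_P$ be the span of the spaces
$\B_0(J)\Omega$, where $J$ runs over the components of $S^1\setminus P$.

A field in $\m_P$ which vanishes on $P$ has opposite derivatives at
consecutive points. Since $n$ is odd, it is zero. In the same way an element
of $\Gamma$ with break points in $P$ is determined by its values on $P$. Put
$Q_k=(p_1,p_2,p_3,p_k)$ for $4\le k\le n$. The $f_{Q_k}$ are linearly
independent modulo $\m$, because only $f_{Q_k}$ has a break at $p_k$. So
together with $\m$ they span $\m_P$, and evaluation on $P$ is an isomorphism
$\m_P\to\RR^n$. For $X\in\m$ and $\tau=(\tau_4,\dots,\tau_n)$ define
\begin{equation}\label{chart}
\Phi(X,\tau)=\Exp(X)\,\varphi_n\cdots\varphi_4,
\end{equation}
where $\varphi_k$ is the flow at time $\tau_k$ of the quadruple
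$\varphi_{k-1}\cdots\varphi_4(Q_k)$. The break points of $\Phi(X,\tau)$ lie
in $P$. By the inverse function theorem, $(X,\tau)\mapsto\Phi(X,\tau)|_P$ is
a diffeomorphism from a neighbourhood of zero onto a neighbourhood of
$(p_1,\dots,p_n)$ in $(S^1)^n$.

\begin{proposition}\label{first}
The map $X\mapsto T(X)$ has a unique linear extension from $\m$ to $\m_P$,
with values in the hermitian forms on $\D_P$, with the following property.
Let $\gamma_t=g_t\varphi^{Q(t)}_{\tau(t)}$ with $g_t$, $Q(t)$, $\tau(t)$
smooth, $g_0=\id$, $\tau(0)=0$ and $Q(0)\subset P$. If $f$ is the velocity of
$\gamma_t$ at $t=0$, then
\[
\la\xi,V(\gamma_t)\eta\ra=\la\xi,\eta\ra+it\,T(f)(\xi,\eta)+o(t)
\qquad(\xi,\eta\in\D_P).
\]
These forms are compatible with enlarging $P$, and
$T(g_*f)(U(g)\xi,U(g)\eta)=T(f)(\xi,\eta)$ for $g\in\mob$.
\end{proposition}
\begin{proof}
Fix $\xi,\eta\in\D_P$ and put $h(\gamma)=\la\xi,(V(\gamma)-1)\eta\ra$.

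\emph{Step 1: $h$ is almost additive.} Let $\gamma$ be either $\Exp(X)$ with
$|X|\le\epsilon$, or $\varphi^Q_\tau$ with $|\tau|\le\epsilon$ and $Q$
sufficiently close to a quadruple in $P$. Let $x\Omega$ be one of the terms
making up $\xi$ or $\eta$. Where $x$ is localized, $\gamma$ equals some
$g\in\mob$ at distance $O(\epsilon)$ from the identity, and
\[
(V(\gamma)-1)x\Omega=(\Ad U(g)(x)-x)V(\gamma)\Omega+x(V(\gamma)-1)\Omega .
\]
By Lemma \ref{vac}, $V(\gamma)-1$ and its adjoint are $O(\mu(\epsilon))$ on
$\xi$, $\eta$ and $\Omega$, uniformly in $Q$. For a fixed number of such maps
$\gamma_1,\dots,\gamma_r$, with unitaries $V_k=V(\gamma_k)$, write
$V_r\cdots V_1-1=\sum_kV_r\cdots V_{k+1}(V_k-1)$. This gives
\[
\la\xi,(V_r\cdots V_1-1)\eta\ra=\sum_k h(\gamma_k)+O(\mu(\epsilon)^2).
\]
The same formula for $\xi=\eta=\Omega$ shows that $V_r\cdots V_1$ and
$V(\gamma_r\cdots\gamma_1)$ differ by a phase $1+O(\mu(\epsilon)^2)$. Hence
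\begin{equation}\label{add}
h(\gamma_r\cdots\gamma_1)=\sum_kh(\gamma_k)+O(\mu(\epsilon)^2).
\end{equation}
Since $\D_P$ is dense, we also see that $V(\Phi(X,\tau))\to1$ strongly as
$(X,\tau)\to0$.

\emph{Step 2: derivatives along the flows.} Put
$h_Q(\tau)=h(\varphi^Q_\tau)$. By (\ref{add}) and (\ref{dini}) the limit
$\ell_Q(\tau)=\lim_k2^kh_Q(2^{-k}\tau)$ exists, and for small $\tau$
\[
|\ell_Q(\tau)-h_Q(\tau)|\le C\sum_{k\ge0}2^k\mu(2^{-k-1}|\tau|)^2
\le C|\tau|\int_0^{|\tau|}\frac{\mu(s)^2}{s^2}\,ds .
\]
Since $\mu(s)^2=o(s)$, (\ref{add}) shows that $\ell_Q$ is additive. It is
bounded near zero, so it is linear. Thus
$h_Q(\tau)=\tau\,\ell_Q(1)+o(\tau)$, uniformly in $Q$.

\emph{Step 3: $\ell_Q(1)$ is continuous in $Q$ at each $Q_*\subset P$.} By
Step 2 it suffices to prove this for $h_Q(\tau)$, with $\tau$ small and
fixed. Choose a point $p\notin Q_*$ and put $p'=\varphi^{Q_*}_\tau(p)$. For
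$Q$ near $Q_*$, the charts (\ref{chart}) for five points give maps $\zeta_Q$
and $\zeta'_Q$, with break points in $Q_*\cup\{p\}$ and $Q_*\cup\{p'\}$
respectively, such that
\[
\zeta_Q:(Q_*,p)\mapsto(Q,p),\qquad
\zeta'_Q:(Q_*,p')\mapsto(Q,\varphi^Q_\tau(p)).
\]
Then $\varphi^Q_\tau\zeta_Q=\zeta'_Q\varphi^{Q_*}_\tau$, because both sides
have their break points in $Q_*\cup\{p\}$ and agree there. By Step 1,
$V(\zeta_Q)$ and $V(\zeta'_Q)$ tend strongly to $1$ as $Q\to Q_*$. Hence
$V(\varphi^Q_\tau)\to V(\varphi^{Q_*}_\tau)$.

\emph{Step 4: linearity.} The preceding steps give
\[
h(\Phi(X,\tau))=i\la\xi,T(X)\eta\ra+\sum_k\tau_k\ell_{Q_k}(1)+o(|X|+|\tau|).
\]
Define $iT(X+\sum\tau_kf_{Q_k})(\xi,\eta)$ to be the linear part of this
expression. For any quadruple $Q\subset P$ we can write
$\varphi^Q_s=\Phi(X(s),\tau(s))$ with smooth $X(s)$ and $\tau(s)$. Comparing
values on $P$ gives $f_Q=X'(0)+\sum\tau_k'(0)f_{Q_k}$. Therefore
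$\ell_Q(1)=iT(f_Q)(\xi,\eta)$.

The stated expansion now follows from (\ref{add}) and Steps 2 and 3. The
formula for $T(f_Q)$ as a derivative also gives uniqueness and compatibility.
It gives hermiticity and covariance because $V(\gamma^{-1})=V(\gamma)^*$ and
$V(g\gamma g^{-1})=U(g)V(\gamma)U(g)^*$.
\end{proof}

\section{Construction of the stress-energy tensor}\label{sec:T}

Let $F$ be a limit function for $(a,b)$. For almost every small $t$ we have
$W(t)=\lambda(t)V(\gamma_t)$ with a scalar $\lambda(t)$. Moreover
$G(it)=\lambda(t)(1+o(t))$, because $d(\gamma_t)^2=o(t)$. So Lemma
\ref{julia}(ii) gives the following comparison rule.
\begin{itemize}
\item[(C)] Let $H$ be holomorphic on $\mathbb S$, with $|H|\le1$ and
$H(it)=\la\Psi,Z_tW(t)Z'_t\Psi\ra$ for unitaries $Z_t$, $Z'_t$. If
$Z_tV(\gamma_t)Z'_t$ has rate $-\alpha$ at $\Psi$, then
$\delta[H]=\delta[G]+\alpha$.
\end{itemize}
Its first consequence is a lower bound on local energy.

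\begin{proposition}\label{pos}
There are a closed positive form $q$ on $\H$, invariant under the unitaries
of $\B(-\infty,0)$, and a number $0\le\delta_0\le\kappa\log(b/a)$, such that
$T(k_{a,b})=q-\delta_0$ on $\D_P$ for all $P\supset\{0,a,b,\infty\}$.
\end{proposition}
\begin{proof}
By (\ref{incr}) and (\ref{lsc}) we can choose $F$ with
$\delta_0:=\delta[G]\le\kappa\log(b/a)$. Put
\[
q(\xi,\xi)=\lim_{x\downarrow0}\pi\cot(\pi x)\,\re\la\xi,(1-F(x))\xi\ra .
\]
This is an increasing limit of bounded positive forms, so it is closed. It is
invariant because $F$ commutes with $\B(-\infty,0)$. For a unit vector
$\xi\in\D_P$ apply (C) to $H=\la\xi,F\xi\ra$, using (\ref{decomp}) and
Proposition \ref{first}.
\end{proof}

For $n\ge4$ let $\theta_l=2\pi l/n$. There is a M\"obius map taking
$(0,a,b,\infty)$ to $(\theta_0,\theta_1,\theta_2,\theta_3)$ when
$b/a=4\cos^2(\pi/n)$. Let $k_n\ge0$ be the image of $k_{a,b}$ under this map.
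It is supported in $[\theta_0,\theta_3]$. On an arc $I$ of length $\ell$ one
has $\int_I\beta_I\,d\theta=\ell^2/6+O(\ell^4)$. So by (\ref{kab}) the mean
value $\bar k_n$ of $k_n$ satisfies
\begin{equation}\label{mean}
C^{-1}n^{-2}\le\bar k_n\le Cn^{-2}.
\end{equation}

Write $R_\theta f=f(\,\cdot-\theta)$. For a $C^1$ piecewise M\"obius field
$f$, the distribution $\nu_f=f'''+f'$ is a finite sum of point masses, with
Fourier coefficients $i(m-m^3)\hat f_m$. We claim that
\begin{equation}\label{part}
\sum_{l=0}^{n-1}e^{im\theta_l}R_{\theta_l}k_n
=n\,(\hat k_n)_m\,e^{im\theta}\qquad(m=0,\pm1).
\end{equation}
If $f$ is the left side, $\nu_f$ is carried by the $\theta_l$, with masses
proportional to $e^{im\theta_l}$. Its $m$-th coefficient is zero, so
$\nu_f=0$. Thus $f$ has only the frequencies $0,\pm1$. They are congruent to
$m$ modulo $n$, and (\ref{part}) follows.

Call a form \emph{bounded with constant $K$} if its modulus on $(\xi,\eta)$
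is at most $K\|(1+L_0)^{1/2}\xi\|\|(1+L_0)^{1/2}\eta\|$. By Proposition
\ref{pos} each $T(R_{\theta_l}k_n)$ is at least $-\kappa\log4$. By
(\ref{part}) their sum is $n\bar k_nL_0$. Hence, on $\D_P$ for any $P$
containing all the $\theta_l$,
\begin{equation}\label{twosided}
-\kappa\log4\le T(k_n)\le n\bar k_nL_0+n\kappa\log4 .
\end{equation}
Since $\D_P$ is a core, $T(k_n)$ extends to a form on $\D(L_0^{1/2})$ which
is bounded with constant $Cn$. Up to an additive constant this extension is a
restriction of the closed form of Proposition \ref{pos}, transported by the
M\"obius map. Therefore
\begin{equation}\label{locT}
T(k_n)(x^*\xi,\eta)=T(k_n)(\xi,x\eta)
\end{equation}
for smooth $x$ localized outside $[\theta_0,\theta_3]$.

Let $\mathfrak l$ be the complex span of the M\"obius transforms of all the
$k_n$. By Proposition \ref{first} and the core property, $T$ defines a linear
M\"obius covariant map from $\mathfrak l$ to bounded forms on
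$\D(L_0^{1/2})$. Let $T(f)_m$ be the component of $T(f)$ which lowers the
eigenvalue of $L_0$ by $m$, so that $T(R_\theta f)_m=e^{-im\theta}T(f)_m$.
For $m=0,\pm1$ let $L_m=T(e^{im\theta})$ be the usual M\"obius generators.

\begin{lemma}\label{modes}
For $|m|\ge2$ there are operators $L_m$ on the finite energy vectors such
that $T(f)_m=\hat f_mL_m$ for all $f\in\mathfrak l$. For $f=k_n$ this
identity also holds when $|m|\le1$. For all $m$ we have
$L_{-m}\subset L_m^*$ and
\begin{equation}\label{Lbound}
\|L_m\xi\|\le C(1+|m|)^4\|(1+L_0)\xi\|.
\end{equation}
\end{lemma}
\begin{proof}
The claim for $|m|\le1$ follows by applying $T$ to (\ref{part}). For
$f,k\in\mathfrak l$ the convolutions $\nu_f*k$ and $\nu_k*f$ are finite
combinations of rotations of $k$ and of $f$. They have the same Fourier
coefficients, so they are equal. Applying $T$ we find
\[
(m-m^3)\big(\hat f_m\,T(k)_m-\hat k_m\,T(f)_m\big)=0 .
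\]
For $|m|\ge2$ take $k=k_n$ with $n=12|m|$. On the support of $k_n$ the phase
$m\theta$ varies by $\pi/2$, so $|(\hat k_n)_m|\ge\bar k_n/\sqrt2$. Set
$L_m=T(k_n)_m/(\hat k_n)_m$. By (\ref{mean}) this form is bounded with
constant $C|m|^3$. As it shifts the energy by $m$, it is given by an operator
satisfying (\ref{Lbound}). The relation between $L_m$ and $L_{-m}$ holds
because $T(k_n)$ is hermitian.
\end{proof}

For smooth $\chi$ define $\Theta(\chi)=\sum\hat\chi_mL_m$ on $\D(L_0)$. These
operators preserve $C^\infty(L_0)$, and they extend $T$ on $\m$. The bound
(\ref{Lbound}) applies both to $\Theta(\chi)$ and to
$[L_0,\Theta(\chi)]=i\Theta(\chi')$. So for real $\chi$, $\Theta(\chi)$ is
essentially self-adjoint by Nelson's commutator theorem
\cite[Sect.~X.5]{RS}.

\begin{lemma}\label{field}
If $\chi$ is real and supported in $I$, the closure of $\Theta(\chi)$ is
affiliated with $\B(I)$. Moreover $U(g)\Theta(\chi)U(g)^*=\Theta(g_*\chi)$
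for all $g\in\mob$ and all smooth $\chi$.
\end{lemma}
\begin{proof}
By Lemma \ref{modes} we have, as forms,
\begin{equation}\label{smear}
\Theta(\chi*k_n)=\int\chi(\theta)\,T(R_\theta k_n)\,d\theta ,
\end{equation}
and $\chi*k_n/(2\pi\bar k_n)\to\chi$ in $C^\infty$. With (\ref{locT}) this
shows that $\Theta(\chi)$ commutes on $\D(L_0)$ with $\B_0(I')$. The first
claim follows by Haag duality.

For the second we may take $\chi$ real and supported in an interval $I$. Put
$E=U(g)\Theta(\chi)U(g)^*-\Theta(g_*\chi)$. Conjugate (\ref{smear}) by
$U(g)$, apply Lemma \ref{modes} to $g_*R_\theta k_n$, and let $n\to\infty$.
This shows that the components of $E$ with $|m|\ge2$ vanish. So
$e^{i\theta L_0}Ee^{-i\theta L_0}$ is a trigonometric polynomial in $\theta$.
It commutes with a given $x\in\B_0(gI')$ for small $\theta$, hence for all
$\theta$.

Thus $E$ commutes with the $*$-algebra generated by all rotations of
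$\B_0(gI')$, which is weakly dense in ${\rm B}(\H)$. The identity
$\la E\Omega,y\Omega\ra=\la\Omega,yE\Omega\ra$ holds for $y$ in this algebra,
and hence for all bounded $y$. Since $\la\Omega,E\Omega\ra=0$, it forces
$E\Omega=0$. Then $E$ vanishes on the core $\B_0(gI')\Omega$.
\end{proof}

\begin{theorem}\label{exist}
If $\A$ satisfies {\rm(\ref{hyp})}, then $\A^d$ is diffeomorphism covariant.
\end{theorem}
\begin{proof}
We first derive the Virasoro relations, by a version of the L\"uscher--Mack
argument \cite{FST}. Covariance gives $[L_m,L_n]=(m-n)L_{m+n}$ for $|m|\le1$.
Put $c=2\|L_{-2}\Omega\|^2$ and
\[
K_{m,n}=[L_m,L_n]-(m-n)L_{m+n}-\frac c{12}(m^3-m)\delta_{m+n,0}.
\]
We have $L_n\Omega=0$ for $n\ge-1$. Uniqueness of the vacuum gives
$L_2L_{-2}\Omega=\frac c2\Omega$, and $L_mL_{-2}\Omega=0$ for $m>2$. So
$K_{m,n}\Omega=0$ for $m\ge-1$ and $n\ge-2$. The identity
\[
[L_{-1},K_{m,n}]=-(m+1)K_{m-1,n}-(n+1)K_{m,n-1}
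\]
extends this, by descending induction on $n$, to all $n$ and all $m\ge-1$.

By Lemma \ref{field}, the matrix elements of
$[\Theta(\chi_1),\Theta(\chi_2)]$ between finite energy vectors are
distributions supported on the diagonal. They are annihilated by a power of
$e^{i\theta_1}-e^{i\theta_2}$. So for fixed $r$ the matrix elements of
$K_{m,r-m}$ are polynomials in $m$. Hence $K_{m,n}\Omega=0$ for all $m,n$.

Smear $K_{m,n}$ with two functions supported in a common interval $I$. The
resulting operator and its formal adjoint annihilate $\Omega$ and commute
with $\B_0(I')$. So both vanish on the dense space $\B_0(I')\Omega$, and the
operator is zero. A partition of unity gives $K_{m,n}=0$.

We have a unitary positive energy representation of the Virasoro algebra with
$e^{2\pi iL_0}=1$. It integrates to a strongly continuous projective unitary
representation $V$ of $\diff$ with $V(\Exp\chi)=e^{i\Theta(\chi)}$; see
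\cite{GW,TL} and \cite[Sect.~3.2]{CKLW}. This representation extends $U$. The
group of compactly supported diffeomorphisms of an interval is simple, hence
generated by exponentials. So if $\gamma=\id$ on $I'$, Lemma \ref{field}
gives $V(\gamma)\in\bigcap_{\tilde I\Supset I}\B(\tilde I)=\B(I)$.

Finally let $\gamma(I)=J$ and $I_0\Subset I$. Choose $g\in\mob$ with
$g(I)=J$, and $\gamma_0$ supported in $I$ with $\gamma_0=g^{-1}\gamma$ on
$I_0$. On $\B(I_0)$ we have $\Ad V(\gamma)=\Ad(U(g)V(\gamma_0))$, which takes
values in $\B(J)$. Additivity, and the same argument for $\gamma^{-1}$, give
$V(\gamma)\B(I)V(\gamma)^*=\B(J)$.
\end{proof}

\section{The coefficient of the logarithm}\label{sec:coef}

We keep assumption (\ref{hyp}) and let $c$ be the central charge of $\B$.
Subsection \ref{sub:diff} is now available. By (T), $e^{i\tau\Theta(f_Q)}$
implements $\varphi^Q_\tau$. The Fourier coefficients of $f_Q$ are continuous
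in $Q$ and locally uniformly $O(|m|^{-3})$, so $Q\mapsto f_Q$ is continuous
for $\|\cdot\|_{3/2}$. From (\ref{eb}) and (\ref{decomp}) we conclude that
\begin{equation}\label{rateV}
V(\gamma_t)\ \text{ has rate }\ -\la\Psi,\Theta(k_{a,b})\Psi\ra\
\text{ at every unit vector }\Psi\in\D(L_0).
\end{equation}
The normalizing phase does not contribute, since $\Theta$ has zero vacuum
expectation.

We first show that no entropy is lost in the limit (\ref{lsc}).

\begin{lemma}\label{noloss}
For every limit function for $(a,b)$ and every $R$ we have
$\delta_R(a,b)\le\delta[G]$. Consequently $\MI_\A(R)/\log R\to\kappa$, and
\[
\delta[G]=\lim_{R\to\infty}\delta_R(a,b)=\kappa\log(b/a).
\]
\end{lemma}
\begin{proof}
Let $Q=(a,\frac{a+b}2,b,\infty)$ and $Y_t=e^{-2\pi it\Theta(f_Q)}$. Then
$\Ad Y_t$ agrees with $\Ad\Delta_{(a,\infty)}^{it}$ on $\A(-\infty,a)$ and
with $\Ad\Delta_{(b,\infty)}^{it}$ on $\A(b,\infty)$. So
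$w_t=Y_t\Delta_{(a,\infty)}^{-it}$ is a modular cocycle in $\A(a,\infty)$. By
Connes' converse theorem $w_t=(D\psi:D\omega)_t$ for an n.s.f.\ weight $\psi$
on $\A(a,\infty)$. Its modular group restricts to the vacuum modular group of
$\A(b,\infty)$. By Haagerup's theorem \cite[II, Theorem~5.1]{Ha},
$\psi=\omega\circ\mathcal E$ for an n.s.f.\ operator valued weight
$\mathcal E$ from $\A(a,\infty)$ to $\A(b,\infty)$.

Consider $\id\otimes\mathcal E$ on ${\rm B}(\H)\otimes\A(a,\infty)$. It
commutes with conjugation by the unitaries of $\A(-R,0)'\otimes1$. Hence it
restricts to an n.s.f.\ operator valued weight $\mathcal E_R$ from
$\A(-R,0)\otimes\A(a,\infty)\cong\M_{R,a}$ to $\M_{R,b}$. The weight
$\sigma\circ\mathcal E_R$ is the composition of $\psi$ with the slice map
$\omega\otimes\id$. Let $\psi_R=\omega|_{\M_{R,b}}\circ\mathcal E_R$ and
$X_R=d\psi_R/d\omega'$. Connes cocycles are unchanged by composition with an
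operator valued weight \cite[I, Theorem~4.7]{Ha}. Therefore
\[
(D\psi_R:D\sigma)_t
=(D\psi_R:D(\sigma\circ\mathcal E_R))_t\,(D(\sigma\circ\mathcal E_R):D\sigma)_t
=D_{R,b}^{it}\Delta_{R,b}^{-it}\,w_t .
\]
With $\tilde w_t=\Delta_{(a,\infty)}^{-it}Y_t$, formula (\ref{chain}) gives
\[
X_R^{it}=D_{R,b}^{it}\,F_R(it)\,\tilde w_t .
\]

For $R_n>R$ the weight $\psi_{R_n}$ extends $\psi_R$, so $X_{R_n}\le X_R$ by
(\ref{form}). By Lemma \ref{loewner},
$\la X_R^{it}\Omega,X_{R_n}^{it}\Omega\ra$ is the boundary value of a
holomorphic function bounded by $1$. Pass to a convergent subsequence. By
(\ref{mart}) and (\ref{weak}) the limit $H$ satisfies
\[
H(it)=\la\Omega,\ \tilde w_t^*\,F_R(it)^*\,D_{R,b}^{-it}D_{\infty,b}^{it}\,
W(t)\,\tilde w_t\,\Omega\ra .
\]
At $\Omega$ the family $F_R(it)^*$ has rate $\delta_R(a,b)$. The other
unitary factors have rate zero, and so does $V(\gamma_t)$. Rule (C) gives
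$0\le\delta[H]=\delta[G]-\delta_R(a,b)$.

Choose the $R_n$ so that they realize $\liminf\delta_R(a,b)$. Then
(\ref{lsc}) shows that $\delta_R(a,b)$ converges to its supremum, and this
limit equals $\delta[G]$ for every limit function. Summing increments as in
(\ref{incr}), we see that $\MI_\A(R)/\log R$ tends to this limit divided by
$\log(b/a)$.
\end{proof}

\begin{proposition}\label{value}
$\kappa=c/6$.
\end{proposition}
\begin{proof}
Fix $0<a<b<b'$. Let $\varrho$ be a diffeomorphism compactly supported in
$(a,\infty)$, with $\varrho(b)=b'$ and $\varrho'(b)=1$. Put
$u=V(\varrho)\in\A(a,\infty)$ and $\Psi=u^*\Omega$. Then
$u^*\M_{R,b'}u=\M_{R,b}$, and
\[
u^*\Delta_{R,b'}u=d(\omega\otimes\omega_\Psi)/d\omega'_\Psi ,
\]
the spatial derivative being taken for $\M_{R,b}$. Let $v_t$ and $v'_{R,t}$
be the cocycles $(D\omega_\Psi:D\omega)_t$ of $\A(b,\infty)$ and of
$\M_{R,b}'$. By (\ref{chain}),
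\[
u^*\Delta_{R,b'}^{-it}u=v'_{R,t}\,v_{-t}\,\Delta_{R,b}^{-it},\qquad
v'_{R,t}=(d\omega/d\omega'_\Psi)^{-it}D_{R,b}^{it}.
\]
By martingale convergence $v'_{R,t}$ tends strongly to the corresponding
cocycle $v'_t$ of $\B(0,b)$. Also
$\Delta_{R,a}^{-it}u^*\Delta_{R,a}^{it}\Omega=\Delta_{(a,\infty)}^{-it}\Psi$.
Hence, with $F_R$ referring to $(a,b)$,
\[
\la\Omega,\Delta_{R,b'}^{-it}\Delta_{R,a}^{it}\Omega\ra
=\la\Psi,\ v'_{R,t}\,v_{-t}\,F_R(it)\,\Delta_{(a,\infty)}^{-it}\Psi\ra .
\]
Take limit functions for $(a,b)$ and for $(a,b')$ along a common sequence,
with vacuum expectations $G$ and $H$. By (\ref{weak}),
\[
H(it)=\la\Psi,\ v'_t\,v_{-t}\,W(t)\,\Delta_{(a,\infty)}^{-it}\Psi\ra .
\]

We use the notation of Subsection \ref{sub:diff}, and note that
$E_{(0,a)}=0$. By (\ref{schw}), (\ref{kab}) and (\ref{rateV}), the rates at
$\Psi$ of $v'_t$, $v_{-t}$, $V(\gamma_t)$ and $\Delta_{(a,\infty)}^{-it}$ are
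\[
S_{(0,b)},\qquad-S_{(b,\infty)},\qquad
E_{(b,\infty)}-E_{(0,b)}-E_{(a,\infty)},\qquad E_{(a,\infty)} .
\]
By (\ref{HP1}) and (\ref{HP2}) their sum is $-\frac c6\log(b'/b)$. So (C)
gives $\delta[H]-\delta[G]=\frac c6\log(b'/b)$. By Lemma \ref{noloss} the
left side is $\kappa\log(b'/b)$.
\end{proof}

We now drop assumption (\ref{hyp}) and turn to the converse. In view of what
has been proved, a bound with any constant will do.

\begin{proposition}\label{upper}
If $\A$ is diffeomorphism covariant with central charge $c$, then
$\MI_\A(R)\le\frac c3\log(1+R)+C$.
\end{proposition}
\begin{proof}
The net is split \cite{MTW}. We use the following estimate of Xu
\cite[Sects.~2.1--2.2]{Xu}. Let $\mathcal F_1\subset\A(-1,0)$ and
$\mathcal F_2\subset\A(1,\infty)$ be finite dimensional unital
$*$-subalgebras, and let $\rho_1$, $\rho_0$ be the density matrices of
$\omega$ and of $\omega\otimes\omega$ on $\mathcal F_1\vee\mathcal F_2$. Then
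\begin{equation}\label{xu}
\Tr(\rho_0^{-1/4}\rho_1\rho_0^{-1/4})^2\le Z:=\Tr e^{-2sL_0},
\end{equation}
where $s>0$ depends only on the two intervals. By \cite[Theorem~4.1]{HT},
$Z<\infty$. For any further density matrix $\rho$, the Gibbs variational
principle and the inequality $\Tr e^{2(A+B)}\le\Tr(e^Ae^B)^2$ for hermitian
matrices \cite[Sect.~IX.3]{Bh} give
\begin{equation}\label{tri}
S(\rho\|\rho_0)-2S(\rho\|\rho_1)\le\log\Tr e^{2\log\rho_1-\log\rho_0}\le\log Z .
\end{equation}

Fix a diffeomorphism $\varrho_0:(-1,\infty)\to\RR$ equal to $x/(1+x)$ for
$x\le0$ and to $x$ for $x\ge1$. Put $r=R/(1+R)$, so that $\varrho_0(-r)=-R$.
Extend $\varrho_0|_{[-r,\infty)}$ to a compactly supported diffeomorphism
$\varrho$ of $\RR$, and let $\Psi=V(\varrho)^*\Omega$. On each of $\A(-r,0)$
and $\A(1,\infty)$ the map $\Ad V(\varrho)$ acts as a M\"obius
transformation. So $\MI_\A(R)=S(\omega_\Psi\|\omega\otimes\omega)$ on
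$\A(-r,0)\vee\A(1,\infty)$.

By the split property the two algebras are hyperfinite. This relative entropy
is therefore the supremum of its restrictions to algebras
$\mathcal F_1\vee\mathcal F_2$ with $\mathcal F_1\subset\A(-r,0)$. From
(\ref{tri}), monotonicity and (\ref{HP1}) we obtain
\[
\MI_\A(R)\le2S_{(-r,\infty)}+\log Z
\le\frac c{12}\int_{-r}^0\frac{4(x+r)}{(1+x)^2}\,dx+C
\le\frac c3\log(1+R)+C.\qedhere
\]
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{main}
For every M\"obius covariant net $\A$ on $S^1$ the limit
\[
\kappa(\A)=\lim_{R\to\infty}\frac{\MI_\A(R)}{\log R}\in[0,\infty]
\]
exists. It is finite if and only if $\A^d$ is diffeomorphism covariant. In
that case $\kappa(\A)=c(\A^d)/6$, and $\MI_\A(R)-\kappa(\A)\log R$ is a
nonincreasing function of $R$.
\end{theorem}
\begin{proof}
If the lower limit is finite, apply Theorem \ref{exist}, Lemma \ref{noloss}
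and Proposition \ref{value}. If $\A^d$ is diffeomorphism covariant, the lower
limit is finite by Proposition \ref{upper}, since $\MI_\A\le\MI_{\A^d}$.
\end{proof}

\section{Dual nets, strong additivity and nets admitting no diffeomorphism
symmetry}\label{sec:appl}

\begin{corollary}\label{cor:sa}
A strongly additive M\"obius covariant net $\A$ is diffeomorphism covariant
if and only if $\MI_\A(R)=O(\log R)$ along some sequence $R\to\infty$. In
that case $\MI_\A(R)\sim\frac{c(\A)}6\log R$.
\end{corollary}

By \cite[Theorem~5.5]{CW} the symmetry is then unique. Strong additivity
cannot be omitted here. The nets generated by derivatives of the
${\rm U}(1)$ current have the current net as their dual \cite{GLW}, so they
have $\kappa=1/6$. Yet they are not diffeomorphism covariant \cite{Ko}.

\begin{theorem}\label{dual}
If $\A$ is diffeomorphism covariant, then so is $\A^d$, and
$c(\A^d)\le c(\A)$. Equality holds if and only if $\A$ is strongly additive.
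Hence $\MI_\A(R)\sim\frac{c(\A)}6\log R$ if and only if $\A$ is strongly
additive.
\end{theorem}
\begin{proof}
By Proposition \ref{upper} and Theorem \ref{main}, $\B=\A^d$ is
diffeomorphism covariant. Let $\Theta$, $\Theta^d$ be the stress-energy
tensors of $\A$, $\B$, and $c$, $c^d$ their central charges. Their two-point
functions are $c\,w(f,g)$ and $c^d\,w(f,g)$, where $w$ is the scalar product
of the representation of $\mob$ with lowest weight $2$. That representation
stays irreducible on the group of translations and dilations \cite{GLW}, on
which the two M\"obius representations agree. By Schur's lemma there is
$\lambda\in\CC$ such that
\[
\la\Theta(f)\Omega,\Theta^d(g)\Omega\ra=\lambda\,w(f,g)
\]
for all $f,g$ of finite $\|\cdot\|_{3/2}$ norm. We show that $\lambda=c^d$.

Let $f$ be real and smooth on $\RR$, equal to $0$ for $x\le0$ and to $1$ for
$x\ge1$. On the circle it is $C^1$ and piecewise smooth. By (T), for small
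$s$ the unitary $e^{is\Theta(f)}e^{-is\Theta^d(f)}$ commutes with
$\A(-\infty,-1)$ and with $\A(2,\infty)$. So it lies in $\B(-1,2)$. It
therefore commutes with $e^{it\Theta^d(g)}$ for every real smooth field $g$
on $S^1$ vanishing on $[-1,2]$. Differentiating the vacuum expectation of the
commutator in $s$ and $t$, we find that $(\lambda-c^d)\,w(f,g)$ is real.

If $g\ge0$ is nonzero and compactly supported in $(-\infty,-1)$, then
$w(f,g)$ is a nonzero real multiple of $\iint f(x)g(y)(x-y)^{-4}dx\,dy>0$. So
$\lambda$ is real. If instead $g(x)=x^2$ for large $|x|$, then the imaginary
part of $w(f,g)$ is a nonzero multiple of $\int fg'''dx=2$. So $\lambda=c^d$.

It follows that, for all smooth $f$,
\[
\|\Theta(f)\Omega-\Theta^d(f)\Omega\|^2=(c-c^d)\,w(f,f),
\]
and therefore $c^d\le c$. If $\A$ is strongly additive, then $\A=\B$, and
$c=c^d$ by \cite[Corollary~5.6]{CW}.

Conversely suppose that $c=c^d$. Let $f$ be real and smooth, with support in
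a bounded interval $J$. The self-adjoint operators $\Theta(f)$ and
$\Theta^d(f)$ are affiliated with $\B(J)$ and agree on $\Omega$. So they
agree on $\B_0(J')\Omega$, which is a core for the second one, and hence they
are equal. Given a bounded interval $I$, take such an $f$ with $f=\beta_I$ on
$I$. Then $e^{-2\pi it\Theta^d(f)}=e^{-2\pi it\Theta(f)}$ implements the
vacuum modular group of $\B(I)$ and leaves $\A(I)$ invariant. Since $\Omega$
is cyclic for $\A(I)$, Takesaki's theorem gives $\A(I)=\B(I)$. So $\A$ is
strongly additive. The last claim follows from Theorem \ref{main}.
\end{proof}

The Virasoro nets with $c>1$ are not strongly additive \cite{BSM}. For them
the coefficient of the logarithm is thus strictly smaller than $c/6$.

\begin{corollary}\label{cor:quant}
For every M\"obius covariant net,
\[
6\kappa(\A)\in\Big\{1-\frac6{(m+2)(m+3)}:\ m=1,2,\dots\Big\}\cup[1,\infty].
\]
If $\A$ is the tensor product of an infinite sequence of M\"obius covariant
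nets, then neither $\A$ nor $\A^d$ is diffeomorphism covariant.
\end{corollary}
\begin{proof}
The first claim follows from Theorem \ref{main} and the list of possible
central charges, recalled in \cite[Sect.~2.2]{CW}. In particular
$\kappa\ge1/12$ for every net. Mutual information is additive on finite
tensor products and decreases under restriction to subalgebras. So an
infinite tensor product has $\kappa=\infty$. Now apply Proposition
\ref{upper} and Theorem \ref{main}.
\end{proof}

For the strongly additive examples of \cite[Sect.~6]{CW}, the obstruction to
diffeomorphism symmetry is therefore an excess of vacuum entanglement at
short distances. By Corollary \ref{cor:sa}, a strongly additive net can have
no other obstruction.

\begin{thebibliography}{99}
\small
\bibitem{Al} P.M. Alberti: A note on the transition probability over
$C^*$-algebras. Lett. Math. Phys. {\bf 7} (1983), 25--32.
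\bibitem{Ar} H. Araki: Relative entropy of states of von Neumann algebras.
Publ. RIMS {\bf 11} (1976), 809--833; II, ibid. {\bf 13} (1977), 173--192.
\bibitem{BCM} V. Benedetti, H. Casini, P.J. Martinez: Mutual information of
generalized free fields. arXiv:2210.00013.
\bibitem{Bh} R. Bhatia: {\it Matrix Analysis}. Springer, 1997.
\bibitem{BSM} D. Buchholz, H. Schulz-Mirbach: Haag duality in conformal
quantum field theory. Rev. Math. Phys. {\bf 2} (1990), 105--125.
\bibitem{Bu} D. Bures: An extension of Kakutani's theorem on infinite product
measures to the tensor product of semifinite $w^*$-algebras. Trans. Amer.
Math. Soc. {\bf 135} (1969), 199--212.
\bibitem{CC} P. Calabrese, J. Cardy: Entanglement entropy and quantum field
theory. J. Stat. Mech. (2004), P06002.
\bibitem{CKLW} S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner: From vertex
operator algebras to conformal nets and back. Mem. Amer. Math. Soc. {\bf 254}
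(2018), no. 1213.
\bibitem{CW} S. Carpi, M. Weiner: On the uniqueness of diffeomorphism
symmetry in conformal field theory. Commun. Math. Phys. {\bf 258} (2005),
203--221; arXiv:math/0407190.
\bibitem{Co} A. Connes: On the spatial theory of von Neumann algebras.
J. Funct. Anal. {\bf 35} (1980), 153--164.
\bibitem{FHSW} T. Faulkner, S. Hollands, B. Swingle, Y. Wang: Approximate
recovery and relative entropy I. Commun. Math. Phys. {\bf 389} (2022),
349--397.
\bibitem{FR} O. Fawzi, R. Renner: Quantum conditional mutual information and
approximate Markov chains. Commun. Math. Phys. {\bf 340} (2015), 575--611.
\bibitem{FJ} K. Fredenhagen, M. J\"or\ss: Conformal Haag--Kastler nets,
pointlike localized fields and the existence of operator product expansions.
Commun. Math. Phys. {\bf 176} (1996), 541--554.
\bibitem{FST} P. Furlan, G.M. Sotkov, I.T. Todorov: Two-dimensional conformal
quantum field theory. Riv. Nuovo Cimento {\bf 12} (1989), no. 6, 1--202.
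\bibitem{GW} R. Goodman, N.R. Wallach: Projective unitary positive-energy
representations of ${\rm Diff}(S^1)$. J. Funct. Anal. {\bf 63} (1985),
299--321.
\bibitem{GLW} D. Guido, R. Longo, H.-W. Wiesbrock: Extensions of conformal
nets and superselection structures. Commun. Math. Phys. {\bf 192} (1998),
217--244.
\bibitem{Ha} U. Haagerup: Operator valued weights in von Neumann algebras I,
II. J. Funct. Anal. {\bf 32} (1979), 175--206; {\bf 33} (1979), 339--361.
\bibitem{HT} A.G. Henriques, J.E. Tener: A genus zero functorial CFT
associated to the vacuum sector of a conformal net. arXiv:2608.24437.
\bibitem{Ho} S. Hollands: Relative entropy for coherent states in chiral CFT.
Lett. Math. Phys. {\bf 110} (2020), 713--733.
\bibitem{HLW} C. Holzhey, F. Larsen, F. Wilczek: Geometric and renormalized
entropy in conformal field theory. Nucl. Phys. B {\bf 424} (1994), 443--467.
\bibitem{KLLMS} I.H. Kim, X. Li, T.-C. Lin, J. McGreevy, B. Shi: Chiral
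Virasoro algebra from a single wavefunction. arXiv:2403.18410.
\bibitem{Ko} S. K\"oster: Absence of stress energy tensor in ${\rm CFT}_2$
models. arXiv:math-ph/0303053.
\bibitem{KF} J. Kudler-Flam: Proof of the entropic $c$-theorem.
arXiv:2610.40874.
\bibitem{LX} R. Longo, F. Xu: Relative entropy in CFT. Adv. Math. {\bf 337}
(2018), 139--170.
\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner: Conformal covariance and
the split property. Commun. Math. Phys. {\bf 357} (2018), 379--406.
\bibitem{Pa} L. Panebianco: A formula for the relative entropy in chiral CFT.
Lett. Math. Phys. {\bf 110} (2020), 2363--2381; arXiv:1911.10136.
\bibitem{Ra} R.C. Rashkov: The entropic $c$-theorem from modular theory:
Connes--Radon--Nikodym cocycles, null energy and the central charge at fixed
points in $d=2$. arXiv:2611.24396.
\bibitem{RS} M. Reed, B. Simon: {\it Methods of Modern Mathematical Physics
II}. Academic Press, 1975.
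\bibitem{TL} V. Toledano Laredo: Integrating unitary representations of
infinite-dimensional Lie groups. J. Funct. Anal. {\bf 161} (1999), 478--508.
\bibitem{VWZ} S. Vardhan, A.Y. Wei, Y. Zou: Petz recovery from subsystems in
conformal field theory. arXiv:2307.14434.
\bibitem{We} M. Weiner: {\it Conformal covariance and related properties of
chiral QFT}. PhD thesis, Roma ``Tor Vergata'', 2005; arXiv:math/0703336.
\bibitem{Xu} F. Xu: Mutual information and the global index for conformal
nets. arXiv:2612.01718.
\end{thebibliography}
\end{document}
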